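\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm,esint}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Loss of ellipticity in periodic homogenization]{Loss of ellipticity in the periodic homogenization of $p$-Laplace type equations}
\author{Claude}
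\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the effective operator of a periodic monotone equation of $p$-Laplace type inherits the ellipticity and continuity bounds of the $p$-Laplacian. It does so for every medium if and only if $4/3\le p\le4$ in dimension two, and if and only if $2\le p\le 4$ in higher dimensions. Outside these ranges we find the optimal exponents of monotonicity and continuity. The counterexamples have a scalar coefficient bounded between positive constants. They are obtained by prescribing a corrector that is nearly flat along a snowflake curve and then solving the cell problem for the coefficient. As an application of the positive part, we prove the large-scale Lipschitz estimate for degenerate equations with $2\le p\le4$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study the limit $\epsilon\downarrow0$ of the equation
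\begin{equation}\label{eq:eps}
\dv A\left(\frac{x}{\epsilon},Du^\epsilon\right)=0
\end{equation}
in a domain of $\R^d$, $d\ge2$. The field $A(x,\xi)$ is measurable and periodic in $x$, and it behaves in $\xi$ like the field of the $p$-Laplacian, $1<p<\infty$. The model case is
\begin{equation}\label{eq:model}
A(x,\xi)=a(x)(\mu^2+|\xi|^2)^{(p-2)/2}\xi,
\end{equation}
where $\mu\ge0$ and the scalar $a$ lies between two positive constants.

It is classical that \eqref{eq:eps} homogenizes (\cite{FM,CDD,DD}). For fixed Dirichlet data, $u^\epsilon$ converges weakly in $W^{1,p}$ to the solution of an effective equation
\begin{equation}\label{eq:eff}
\dv\ol A(D\ol u)=0.
\end{equation}
The $C^{1,\gamma}$ theory of $p$-Laplace type equations requires the derivative of the field to be bounded and elliptic, both at the scale $(\mu+|\xi|)^{p-2}$. We call this property \emph{$p$-structure}, and we ask whether it passes from $A$ to $\ol A$.

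One of the two bounds always passes: the upper one if $p\ge2$, and the lower one if $p\le 2$. The difficulty with the other is that the gradient of the corrector may be very small on part of the cell, even when its mean is large. For $p>2$, the general theory gives only
\[
(\ol A(\xi)-\ol A(\eta))\cdot(\xi-\eta)\ge c|\xi-\eta|^p
\]
in the degenerate case $\mu=0$. This does not prevent the linearization of \eqref{eq:eff} from degenerating at a nonzero slope. The problem was raised by Clozeau and Gloria \cite{CG}, who need the missing bound for their quantitative two-scale expansion. The same gap is behind the work of Koch and Sch\"affner \cite{KS} on uniform gradient estimates. To our knowledge, the general question has been open for every $p\ne2$.

We answer it for all $p$ and $d$ (see Section \ref{sec:results}). The $p$-structure is always inherited if $2\le p\le4$, and in the plane also if $4/3\le p<2$. For every other pair $(p,d)$ it can be lost, already in the model case \eqref{eq:model}, and we identify the exact exponents that survive. For $2\le p\le4$, this leads to the analogue of the Avellaneda--Lin Lipschitz estimate for the degenerate equation.

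The counterexamples rely on an idea of Kosygina and Yilmaz \cite{KY}, who showed that homogenization of viscous Hamilton--Jacobi equations need not preserve quasiconvexity. (Their example was recently used in \cite{Jin} to show that stochastic homogenization of such equations can fail.) They choose the corrector first, so that the linearized cell problem has the behavior they want, and then let the equation define the medium. We follow the same order. The new obstacle is that a coefficient defined in this way must stay bounded above and below while the gradient of the corrector degenerates. This leads us to a fractal geometry, and it explains the exponent $4$.

Two questions are not settled here. We do not know whether the Lipschitz estimate holds for all $p$. Also, our coefficients are only measurable. Smooth coefficients admit no uniform bound (Remark \ref{rem:smooth}), but we do not decide whether a single smooth coefficient can have a degenerate effective operator.

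\section{Results}\label{sec:results}

\subsection{Basic notation and standing assumptions}

Periodic means $\Z^d$-periodic. We write $Q=[-\frac12,\frac12]^d$, $\av{g}=\int_Qg$, $p'=p/(p-1)$ and $\xi\wedge\zeta=\xi\otimes\zeta-\zeta\otimes\xi$. In the plane, $z^\perp=(-z_2,z_1)$.

Fix $\mu\ge0$. For a map $G:\R^d\to\R^d$, consider the following conditions, required for all $\xi\ne\eta$ with $S=\mu+|\xi|+|\eta|$ and some constant $K$:
\begin{align*}
(G(\xi)-G(\eta))\cdot(\xi-\eta)&\ge K^{-1}S^{p-\beta}|\xi-\eta|^\beta,\tag{$\mathrm M_\beta$}\\
|G(\xi)-G(\eta)|&\le KS^{p-1-\alpha}|\xi-\eta|^\alpha.\tag{$\mathrm C_\alpha$}
\end{align*}
They become stronger as $\beta$ decreases and as $\alpha$ increases. We say that $G$ has \emph{$p$-structure} if $G(0)=0$ and $(\mathrm M_2)$ and $(\mathrm C_1)$ hold.

We always assume that $A(\,\cdot\,,\xi)$ is measurable and periodic, and that $A(x,\,\cdot\,)$ has $p$-structure with a constant $K=\Lambda$ independent of $x$. This covers \eqref{eq:model}. For $\xi\in\R^d$, the \emph{corrector} is the function $u_\xi\in W^{1,p}_{\rm loc}(\R^d)$, unique up to a constant, such that $u_\xi-\xi\cdot x$ is periodic and $\dv A(x,Du_\xi)=0$. The effective field is
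\[
\ol A(\xi)=\av{A(\,\cdot\,,Du_\xi)},
\]
and $\ol A(0)=0$. In the model case $\ol A=D\ol W$, where $\ol W$ is the differentiable convex function
\begin{equation}\label{eq:W}
\ol W(\xi)=\min_{\phi\ \rm periodic}\frac1p\av{a\,(\mu^2+|\xi+D\phi|^2)^{p/2}}.
\end{equation}

\subsection{Overview of previous results}

The standard arguments (see \cite{FM,DD,CG,KS}) show that $\ol A$ satisfies $(\mathrm M_p)$ and $(\mathrm C_1)$ if $p\ge2$, and $(\mathrm M_2)$ and $(\mathrm C_{p-1})$ if $p\le2$. For non-degenerate equations with $p>2$, the bound $(\mathrm M_2)$ is obtained in \cite{CG} under additional hypotheses, namely statistical isotropy or a condition on the critical sets of the correctors.

Uniform Lipschitz estimates go back to \cite{AL} for linear equations and were extended in \cite{AS} to convex functionals with quadratic growth. For $p\ne2$, large-scale $L^q$ gradient estimates with $q<\infty$ are proved in \cite{KS}, as are large-scale Lipschitz estimates for non-degenerate equations.

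\subsection{Our main results}

Define
\[
\beta_*=\max\left\{2,\frac p2\right\},\qquad
\alpha_*=\begin{cases}
1&\text{if }p\ge2,\\
\min\left\{1,\frac{2(p-1)}{2-p}\right\}&\text{if }p<2\text{ and }d=2,\\
p-1&\text{if }p<2\text{ and }d\ge3.
\end{cases}
\]

\begin{theorem}\label{thm:pos}
The effective field satisfies $(\mathrm M_{\beta_*})$ and $(\mathrm C_{\alpha_*})$ with a constant that depends only on $d$, $p$ and $\Lambda$.
\end{theorem}

Neither exponent can be improved.

\begin{theorem}\label{thm:neg}
Let $d\ge2$ and $\mu\ge0$. In each of the following cases, there is a measurable periodic $a$, bounded between positive constants, such that the effective field of \eqref{eq:model} has the stated property.
\begin{itemize}
\item[(a)] If $p>4$ and $\beta<\beta_*$, then $(\mathrm M_\beta)$ fails for every $K$.
\item[(b)] If $\alpha_*<1$ and $\alpha>\alpha_*$, then $(\mathrm C_\alpha)$ fails for every $K$.
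\end{itemize}
\end{theorem}

\begin{corollary}
Periodic homogenization preserves $p$-structure for all media if and only if either $d=2$ and $4/3\le p\le4$, or $d\ge3$ and $2\le p\le4$.
\end{corollary}

In the example for (a) with $\mu=0$, the field $\ol A$ has zero derivative in the direction $e_2$ at the point $e_1$, see \eqref{eq:flat}. Theorem \ref{thm:pos} also holds for stationary ergodic media, see Remark \ref{rem:random}.

\subsection{Application to large-scale regularity}

\begin{theorem}\label{thm:lip}
Let $2\le p\le4$ and $\mu\ge0$. There is a $C=C(d,p,\Lambda)$ such that every weak solution $u\in W^{1,p}(B_R)$ of $\dv A(x,Du)=0$ satisfies
\[
\fint_{B_r}(\mu+|Du|)^p\le C\fint_{B_R}(\mu+|Du|)^p\quad\text{for all }1\le r\le R.
\]
\end{theorem}

After rescaling, this bounds the averages of $|Du^\epsilon|^p$ on all interior balls of radius at least $\epsilon$, uniformly in $\epsilon$.

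\section{Outline of the proofs}\label{sec:outline}

This section is heuristic. Consider \eqref{eq:model} with $\mu=0$ and $p>2$.

\subsection{The linearized problem}

Differentiating the cell problem in $\xi$ suggests that $D\ol A(\xi)$ is the effective matrix of a linear medium with conductivity comparable to $|Du_\xi|^{p-2}$. By duality, a lower bound on this matrix requires divergence-free fields $j$ whose means span $\R^d$ and for which $\av{|Du_\xi|^{2-p}|j|^2}$ is bounded. The flux $A(x,Du_\xi)$ is one such field. For the remaining directions we take $j=XDu_\xi$ with $X$ constant and antisymmetric. The cost is then $\av{|Du_\xi|^{4-p}}$, which is bounded if $p\le4$.

This use of null Lagrangians is in the spirit of the translation method of Murat--Tartar and Lurie--Cherkaev (see \cite{Mil}). In Section \ref{sec:corr} we apply it to differences of correctors, so that no differentiability is needed.

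\subsection{The counterexamples}

To make the linear medium insulating in the direction $e_2$, we want a corridor that crosses the cell in the direction $e_1$ and on which $Du_{e_1}$ is small. The corrector increases by $1$ along the corridor. If the corridor has length $L$ and width $h$, then the gradient is about $1/L$ and the conductance across it is about $L^{2-p}L/h$. Since $Lh\le1$, the best choice is a nearly space-filling corridor, whose conductance is about $h^{p-4}$.

In Section \ref{sec:plane} we build nested corridors of this kind. They give coordinates adapted to a snowflake curve, a periodic version of the quasiconformal maps in \cite{Tuk,Mey}. In these coordinates we write down a function $u$ and a stream function $v$ with $|Dv|$ comparable to $|Du|^{p-1}$. We make their gradients orthogonal by convex integration and \emph{define} $a=|Dv|/|Du|^{p-1}$. See \cite{AFS,BMT} for related constructions of isotropic linear conductivities. The same construction yields all the cases of Theorem \ref{thm:neg}.

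\section{Analysis of correctors}\label{sec:corr}

In this section $c,C>0$ depend only on $d,p,\Lambda$. Let $j\in L^{p'}_{\rm loc}$ be periodic and divergence-free, and let $G\in L^p_{\rm loc}$ be periodic and curl-free. Integration by parts gives
\begin{equation}\label{eq:divcurl}
\av{j\cdot G}=\av j\cdot\av G.
\end{equation}
Similarly, if $G,H\in L^2_{\rm loc}$ are periodic and curl-free, then
\begin{equation}\label{eq:wedge}
\av{G\wedge H}=\av G\wedge\av H.
\end{equation}
If $d=2$, a rotation by $\pi/2$ shows that \eqref{eq:wedge} also holds for two divergence-free fields.

The $p$-structure implies $|A(x,z)|\le\Lambda(\mu+|z|)^{p-1}$ and $A(x,z)\cdot z\ge c(\mu+|z|)^p-C\mu^p$. Since $\av{A(\,\cdot\,,Du_\xi)\cdot Du_\xi}=\ol A(\xi)\cdot\xi$ by \eqref{eq:divcurl}, H\"older's and Young's inequalities give
\begin{equation}\label{eq:energy}
\av{(\mu+|Du_\xi|)^p}\le C(\mu+|\xi|)^p.
\end{equation}

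\begin{proof}[Proof of Theorem \ref{thm:pos}]
Fix $\xi\ne\eta$ with $|\xi|\ge|\eta|$. Replacing $A(x,z)$ by $S^{1-p}A(x,Sz)$ and $\mu$ by $\mu/S$ does not change $\Lambda$, so we may assume that $S=1$. Then $\mu\ge1/3$ or $|\xi|\ge1/3$. Put
\[
w=\mu+|Du_\xi|+|Du_\eta|,\qquad Z=Du_\xi-Du_\eta,\qquad Y=A(\,\cdot\,,Du_\xi)-A(\,\cdot\,,Du_\eta),
\]
\[
\zeta=\av Z=\xi-\eta,\qquad y=\av Y=\ol A(\xi)-\ol A(\eta),\qquad J=\ol A(\xi),\qquad\E=y\cdot\zeta.
\]
We must show that $|\zeta|^{\beta_*}\le C\E$ and $|y|\le C|\zeta|^{\alpha_*}$.

We have $|Z|\le w$ and $|Y|\le\Lambda w^{p-2}|Z|\le \Lambda w^{p-1}$. Moreover, $\E=\av{Y\cdot Z}$ by \eqref{eq:divcurl}. Hence the $p$-structure and \eqref{eq:energy} yield
\begin{equation}\label{eq:basic}
\av{w^{p-2}|Z|^2}+\av{w^{2-p}|Y|^2}\le C\E,\qquad\av{w^s}\le C\quad(0\le s\le p),
\end{equation}
where the first two integrands are set to zero on $\{w=0\}$. Also $|J|\le C$ and $\E\le C$.

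\smallskip
\textbf{Case 1: $p\ge2$.} By the Cauchy--Schwarz inequality,
\[
|y|^2\le\av{w^{p-2}}\av{w^{2-p}|Y|^2}\le C|y||\zeta|,
\]
which gives $(\mathrm C_1)$. If $\mu\ge1/3$, then $w\ge1/3$ and $|\zeta|^{\beta_*}\le|\zeta|^2\le C\E$.

Suppose that $|\xi|\ge1/3$. Then $J\cdot\xi\ge c\av{|Du_\xi|^p}\ge c$. The identity
\[
(J\cdot\xi)\zeta=(J\cdot\zeta)\xi+(\zeta\wedge\xi)J,
\]
together with \eqref{eq:divcurl} and \eqref{eq:wedge}, gives
\[
|\zeta|\le C|\av{A(\,\cdot\,,Du_\xi)\cdot Z}|+C|\av{Z\wedge Du_\xi}|\le C\av{w^{p-1}|Z|}+C\av{w|Z|}.
\]
The first average on the right is at most $\av{w^p}^{1/2}\av{w^{p-2}|Z|^2}^{1/2}\le C\E^{1/2}$. If $p\le4$, the second satisfies
\[
\av{w|Z|}\le\av{w^{4-p}}^{1/2}\av{w^{p-2}|Z|^2}^{1/2}\le C\E^{1/2}.
\]
If $p>4$, then $|Z|\le w$ implies $(w|Z|)^{p/2}\le w^{p-2}|Z|^2$, so $\av{w|Z|}\le C\E^{2/p}$. In either case $|\zeta|\le C\E^{1/\beta_*}$.

\smallskip
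\textbf{Case 2: $p<2$.} Now $|\zeta|^2\le\av{w^{2-p}}\av{w^{p-2}|Z|^2}\le C\E$, which gives $(\mathrm M_2)$. Since $(p-1)(p'-2)=2-p$,
\[
|y|^{p'}\le\av{|Y|^{p'}}\le C\av{w^{2-p}|Y|^2}\le C|y||\zeta|.
\]
This gives $(\mathrm C_{p-1})$ and finishes the proof for $d\ge3$.

Let $d=2$ and $q=\max\{2,p'/2\}$, so that $\alpha_*=1/(q-1)$. If $\mu\ge1/3$, then $|y|^2\le C\E\le C|y||\zeta|$, and we are done. Suppose that $|\xi|\ge1/3$. Then $J\cdot\xi\ge c$ by $(\mathrm M_2)$ for the pair $(\xi,0)$. We use the identity $(J\cdot\xi)y=(y\cdot\xi)J+(y\wedge J)\xi$, and apply \eqref{eq:wedge} to the fluxes, which belong to $L^{p'}_{\rm loc}\subset L^2_{\rm loc}$. This gives
\[
|y|\le C\av{w|Y|}+C\av{w^{p-1}|Y|}.
\]
The first average is at most $\av{w^p}^{1/2}\av{w^{2-p}|Y|^2}^{1/2}\le C\E^{1/2}$. If $p\ge4/3$, the second is at most $\av{w^{3p-4}}^{1/2}\av{w^{2-p}|Y|^2}^{1/2}\le C\E^{1/2}$. If $p<4/3$, then $|Y|\le\Lambda w^{p-1}$ implies $(w^{p-1}|Y|)^{p'/2}\le Cw^{2-p}|Y|^2$, so the second average is at most $C\E^{2/p'}$. Thus $|y|^q\le C\E\le C|y||\zeta|$, as required.
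\end{proof}

\begin{remark}\label{rem:random}
Periodicity entered only through \eqref{eq:divcurl} and \eqref{eq:wedge}. Both identities hold for stationary potential and solenoidal fields when $\av{\,\cdot\,}$ denotes expectation (see \cite{JKO}). The same proof therefore applies to stationary ergodic media.
\end{remark}

\section{The construction in two dimensions}\label{sec:plane}

Throughout this section $d=2$ and $\mu=0$. Fix an integer $m\ge1$ and set
\[
M=8m+1,\qquad N=M+2m^2,\qquad\kappa=M/N<1.
\]
Note that $N<M^2$ and that $M^2/N\to32$ as $m\to\infty$. Constants may now depend on $m$ and $p$, but not on the index $k$ below. Define disjoint periodic subsets of $\R$ by
\[
I_0=\left\{r:\dist(r,\Z)>\tfrac1{4N}\right\},\qquad I_k=\left\{r:\tfrac14N^{-k-1}<\dist(r,\Z)\le\tfrac14N^{-k}\right\}\quad(k\ge1).
\]

\begin{lemma}\label{lem:snow}
There are a Lipschitz map $F=(F^1,F^2):\R^2\to\R^2$ with $F(x)-x$ periodic, a finite set $\mathcal X$ of matrices with positive determinant, and disjoint periodic sets $\Omega_k$, $k\ge0$, covering almost all of $\R^2$, such that:
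\begin{itemize}
\item[(i)] $c(N/M^2)^k\le|\Omega_k\cap Q|\le(N/M^2)^k$;
\item[(ii)] $F^2(\Omega_k)\subset I_k$;
\item[(iii)] up to a null set, $\Omega_k$ is the union of a periodic, locally finite family of disjoint open triangles, on each of which $F$ is affine with $DF=\kappa^kXO$ for some $X\in\mathcal X$ and $O\in SO(2)$.
\end{itemize}
\end{lemma}

\begin{proof}
All homeomorphisms in this proof are piecewise affine and preserve orientation. We use the polygonal Schoenflies theorem (see \cite{Moi}): such a homeomorphism between the boundaries of two simple polygons extends to one between the polygons.

\smallskip
\textbf{Step 1: tiles.} Let
\[
T_0=[-\tfrac12,\tfrac12]\times[-\tfrac14,\tfrac14],\qquad T_1=\left([-\tfrac12,\tfrac14]\times[-\tfrac14,\tfrac14]\right)\cup\left([-\tfrac14,\tfrac14]\times[\tfrac14,\tfrac12]\right),
\]
and let $T_{-1}$ be the reflection of $T_1$ in the horizontal axis. These represent a straight corridor, a left turn and a right turn. Each $T_i$ has area $1/2$ and meets $\partial Q$ in two segments of length $1/2$, centered at midpoints of sides. The segment on the left side of $Q$ is the \emph{entrance}, and the other is the \emph{exit}. The rest of $\partial T_i$ consists of two \emph{banks}. Choose homeomorphisms $P_i:T_0\to T_i$ that map the left and right sides of $T_0$ isometrically onto the entrance and the exit, with $P_0$ the identity.

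\smallskip
\textbf{Step 2: substitution.} Divide $Q$ into $M^2$ equal squares, labeled by the pairs $(n_1,n_2)\in\Z^2$ with $|n_1|,|n_2|\le4m$. For each $i$, consider the path of squares that enters $Q$ through $(-4m,0)$, runs straight to $(0,0)$, and then runs straight to the exit of $T_i$. It has $M$ squares. For $l=1,\ldots,m$, replace its step from $(-4m+2l-1,0)$ to $(-4m+2l,0)$ by a detour that climbs $m$ squares, steps to the right, and descends $m$ squares. The new path is self-avoiding and has $N$ squares. These lie in $T_i$ and avoid its banks, because $(m+\frac12)/M<\frac14$.

In each square of the path, place a rotated and translated copy of one of the tiles $M^{-1}T_0$, $M^{-1}T_{\pm1}$, with entrance and exit on the sides through which the path enters and leaves. Consecutive copies share a segment, and all other pairs are disjoint. Their union is a corridor from the middle of the entrance of $T_i$ to the middle of its exit. The closure of its complement in $T_i$ consists of two simple polygons.

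We define a second homeomorphism $P_i':T_0\to T_i$ as follows. Cut the rectangle $T'=[-\frac12,\frac12]\times[-\frac1{4N},\frac1{4N}]$ into $N$ translates of $N^{-1}T_0$. Map them, in order, onto the small tiles by the corresponding rescaled copies of $P_0$ and $P_{\pm1}$. These maps agree on common sides. On the top and bottom sides of $T_0$, let $P_i'=P_i$. On the four remaining vertical segments of $\partial T_0$, interpolate affinely. Finally, extend to the two components of $T_0\setminus T'$ by the Schoenflies theorem. On the vertical sides of $T_0$,
\begin{equation}\label{eq:sides}
P_i'(\pm\tfrac12,r)=P_i(\pm\tfrac12,\varphi(r)),
\end{equation}
where $\varphi$ depends neither on $i$ nor on the sign.

\smallskip
\textbf{Step 3: iteration.} Let $\Sigma_k=\{(s,r):\dist(r,\Z)\le\frac14N^{-k}\}$. We construct homeomorphisms $\Psi_k$ of $\R^2$ that commute with integer translations and have the following property. The set $\Sigma_k$ is tiled by translates $z_0+N^{-k}T_0$, on each of which
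\[
\Psi_k(z)=x_0+M^{-k}OP_i(N^k(z-z_0))
\]
for some $x_0$, some $i$ and some rotation $O$. Let $\Psi_0$ be the identity. To get $\Psi_{k+1}$, replace $P_i$ by $P_i'$ in each of these formulas, and leave $\Psi_k$ unchanged outside $\Sigma_k$. The new map is continuous by \eqref{eq:sides}. It is a homeomorphism because each rectangle keeps its image, and it has the required form on $\Sigma_{k+1}$.

The sets $G_k=\Psi_k(\Sigma_k)$ decrease, and $|G_k\cap Q|=\frac12(N/M^2)^k$. Put $\Omega_0=\R^2\setminus G_1$ and $\Omega_k=G_k\setminus G_{k+1}$ for $k\ge1$. Then (i) holds. Let $\mathcal X$ consist of the identity and the finitely many values of $D(P_i')^{-1}$. For $l>k$, the maps $\Psi_l^{-1}$ coincide on $\Omega_k$ and satisfy (ii) and (iii) there. On $G_l$ we have $|D\Psi_l^{-1}|\le C\kappa^l$. Hence the maps $\Psi_l^{-1}$ are uniformly Lipschitz, and they converge on the dense set $\bigcup_k\Omega_k$. Their limit is the desired $F$.
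\end{proof}

The next lemma is what makes the coefficient scalar.

\begin{lemma}\label{lem:orth}
For every $2\times2$ matrix $X$ with $\det X>0$, there is a constant $C_X$ with the following property. On every triangle there is a Lipschitz map $f=(f^1,f^2)$, equal to $Xx$ on the boundary, such that almost everywhere
\[
Df^1\cdot Df^2=0,\qquad\det Df\ge C_X^{-1},\qquad|Df|\le C_X.
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:lemmas}.
\end{proof}

\begin{proposition}\label{prop:medium}
For every $p\in(1,\infty)$, there is a measurable periodic $a$, bounded between positive constants, such that the corrector $u=u_{e_1}$ of the field $a(x)|\xi|^{p-2}\xi$ satisfies
\begin{equation}\label{eq:grad}
c\kappa^k\le|Du|\le C\kappa^k\quad\text{a.e.\ in }\Omega_k,\ k\ge0,
\end{equation}
and $\ol A(e_1)$ is a positive multiple of $e_1$.
\end{proposition}

\begin{proof}
Let $\ell_k=|I_k\cap[0,1]|\ge\frac14N^{-k}$ and
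\begin{equation}\label{eq:gk}
g_k(x)=\int_{F^2(0)}^{F^2(x)}\mathbf 1_{I_k}(r)\,dr.
\end{equation}
Then $g_k$ is Lipschitz, $g_k-\ell_kx_2$ is periodic, and $Dg_k=\mathbf 1_{\Omega_k}DF^2$ almost everywhere. The series $v_0=\sum_k\kappa^{k(p-2)}g_k$ defines a Lipschitz function, since its $k$-th term vanishes at the origin and has Lipschitz constant at most $C\kappa^{k(p-1)}$.

Apply Lemma \ref{lem:orth}, after a rotation and a multiplication by $\kappa^k$, on each triangle $\tau$ of $\Omega_k$, and make the choices periodically. We obtain maps $f_\tau$ that equal $F$ on $\partial\tau$ and satisfy
\[
Df^1_\tau\cdot Df^2_\tau=0,\qquad\det Df_\tau\ge c\kappa^{2k},\qquad|Df_\tau|\le C\kappa^k.
\]
The constants are uniform because $\mathcal X$ is finite. In particular, $Df_\tau^2$ is a positive multiple of $(Df_\tau^1)^\perp$, and both have length comparable to $\kappa^k$. Extend $f_\tau-F$ by zero outside $\tau$ and set
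\[
u=F^1+\sum_k\sum_{\tau\subset\Omega_k}(f_\tau^1-F^1),\qquad v=v_0+\sum_k\kappa^{k(p-2)}\sum_{\tau\subset\Omega_k}(f_\tau^2-F^2).
\]
The terms of these sums live on disjoint triangles and have uniformly bounded gradients, so $u$ and $v$ are Lipschitz. On $\tau\subset\Omega_k$, we have $Du=Df^1_\tau$ and $Dv=\kappa^{k(p-2)}Df_\tau^2$. Thus \eqref{eq:grad} holds, and the periodic function
\[
a:=\frac{|Dv|}{|Du|^{p-1}}
\]
lies between two positive constants almost everywhere. By construction,
\[
a|Du|^{p-2}Du=(\partial_2v,-\partial_1v).
\]
This field is divergence-free, and its mean is $\left(\sum_k\kappa^{k(p-2)}\ell_k\right)e_1$. Since $u-x_1$ is periodic, $u$ is the corrector.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $p>4$ and $b\in(2,p/2)$. If $m$ is large enough, the medium of Proposition \ref{prop:medium} satisfies
\begin{equation}\label{eq:flat}
|\ol A(e_1+te_2)-\ol A(e_1)|\le Ct^{b-1}\quad\text{for all }t\in(0,\tfrac12].
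\end{equation}
\end{lemma}

\begin{proof}
Since $\log M/\log N\to\frac12$ as $m\to\infty$, we can fix $m$ so that $M^{p-2}N^{1-p}\le N^{-b}$. Given $t\in(0,1]$, choose $k\ge0$ with $N^{-k-1}<t\le N^{-k}$, and let $\psi=g_k/\ell_k$ with $g_k$ from \eqref{eq:gk}. Then $\psi-x_2$ is periodic and $t|D\psi|\le C\kappa^k\mathbf 1_{\Omega_k}$.

We use $u+t\psi$ as a competitor in \eqref{eq:W}, together with the inequality
\[
|z+z'|^p\le|z|^p+p|z|^{p-2}z\cdot z'+C(|z|+|z'|)^{p-2}|z'|^2.
\]
By \eqref{eq:divcurl}, the first-order term contributes $t\ol A(e_1)\cdot e_2=0$. Hence \eqref{eq:grad} and Lemma \ref{lem:snow}(i) give
\[
\omega(t):=\ol W(e_1+te_2)-\ol W(e_1)\le C\kappa^{kp}(N/M^2)^k=C(M^{p-2}N^{1-p})^k\le Ct^b.
\]
The function $\omega$ is convex and $\omega(0)=\omega'(0)=0$. Therefore $\omega\ge0$, and for $t\le\frac12$,
\[
0\le\ol A(e_1+te_2)\cdot e_2=\omega'(t)\le\omega(2t)/t\le Ct^{b-1}.
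\]
Finally, $\ol W$ is $p$-homogeneous, so $\ol A(\xi)\cdot\xi=p\ol W(\xi)$. It follows that
\[
(\ol A(e_1+te_2)-\ol A(e_1))\cdot e_1=p\,\omega(t)-t\omega'(t)=O(t^b).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg} for $d=2$ and $\mu=0$]
For (a), take $b>\beta$ in Lemma \ref{lem:flat}. Then $(\mathrm M_\beta)$ fails for the pair $(e_1+te_2,e_1)$ as $t\downarrow0$.

In (b), we have $p<4/3$ and $\alpha>1/(p'/2-1)$. Choose $b\in(2,p'/2)$ with $\alpha(b-1)>1$. Let $\tilde a$ be the coefficient given by Lemma \ref{lem:flat} for the exponent $p'$, with correctors $\tilde u_\xi$ and effective field $\tilde A$. Put $a=\tilde a^{1-p}$. We use the classical duality between potentials and stream functions. The field
\[
G=\left(\tilde a|D\tilde u_\xi|^{p'-2}D\tilde u_\xi\right)^\perp\in L^p_{\rm loc}
\]
is periodic and curl-free, with mean $\tilde A(\xi)^\perp$. Moreover, $a|G|^{p-2}G=(D\tilde u_\xi)^\perp$ is divergence-free. So $G$ is the gradient of a corrector for $a$, and $\ol A(\tilde A(\xi)^\perp)=\xi^\perp$.

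The points $\eta_t=\tilde A(e_1+te_2)^\perp$ thus satisfy
\[
\eta_0\ne0,\qquad|\eta_t-\eta_0|\le Ct^{b-1},\qquad|\ol A(\eta_t)-\ol A(\eta_0)|=t.
\]
This rules out $(\mathrm C_\alpha)$.
\end{proof}

\section{Extension to higher dimensions}\label{sec:higher}

We regard the planar coefficients as functions on $\R^d$ that do not depend on $x_3,\ldots,x_d$. By uniqueness, the periodic parts of the correctors do not depend on these variables either. For $\xi$ in the span of $e_1$ and $e_2$, the corrector and $\ol A(\xi)$ are the planar ones.

\begin{proof}[Proof of Theorem \ref{thm:neg} in the remaining cases]
First let $d\ge3$ and $\mu=0$. Part (a) follows from the planar case. In (b), we have $p<2$ and $\alpha>p-1$. Choose $m$ so large that
\[
\nu:=\frac{\log(M^2/N)}{\log(N/M)}<\alpha-(p-1),
\]
and take $a$ and $u$ from Proposition \ref{prop:medium}. For $t=\kappa^k$, put $Z=Du_{e_1+te_3}-Du$. The third component of $Z$ equals $t$, so $|Z|\ge t$. The function $s\mapsto(s_0+s)^{p-2}s^2$ is increasing for each $s_0\ge0$. Hence, by \eqref{eq:divcurl} and the $p$-structure of $A$,
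\[
t\,|\ol A(e_1+te_3)-\ol A(e_1)|\ge c\av{(2|Du|+|Z|)^{p-2}|Z|^2}\ge ct^2\av{(2|Du|+t)^{p-2}}.
\]
On $\Omega_k$ we have $|Du|\le Ct$, and $|\Omega_k\cap Q|\ge c(N/M^2)^k=ct^\nu$. Therefore
\[
|\ol A(e_1+te_3)-\ol A(e_1)|\ge ct^{p-1+\nu},
\]
and $(\mathrm C_\alpha)$ fails as $k\to\infty$.

Now let $d\ge2$ and $\mu>0$. Keep the coefficient constructed for $\mu=0$, and indicate the dependence on $\mu$ by a subscript. By \eqref{eq:W},
\[
\lambda^{-p}\ol W_\mu(\lambda\xi)=\ol W_{\mu/\lambda}(\xi)\to\ol W_0(\xi)\quad\text{as }\lambda\to\infty.
\]
These functions are convex and differentiable, so $\lambda^{1-p}\ol A_\mu(\lambda\xi)\to\ol A_0(\xi)$. Thus $(\mathrm M_\beta)$ or $(\mathrm C_\alpha)$ for $\ol A_\mu$ would imply the same condition for $\ol A_0$, which is false.
\end{proof}

\begin{remark}\label{rem:smooth}
Let $a_n$ be mollifications of one of these coefficients. They obey the same bounds and converge to $a$ almost everywhere. The energies \eqref{eq:W} then converge pointwise, and so do their gradients. Consequently, no single constant $K$ works in Theorem \ref{thm:neg} for all smooth coefficients with these bounds.
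\end{remark}

\section{The Lipschitz estimate}\label{sec:lip}

We use the excess-decay scheme of \cite{AS}. Constants in this section depend only on $d,p,\Lambda$. Fix a nonnegative $\chi\in C_c^\infty(B_d)$ with $\sum_{z\in\Z^d}\chi(\,\cdot+z)=1$. For a solution $u$ of $\dv A(x,Du)=0$, let
\[
U=\chi*u,\qquad\Phi(r)=\left(\fint_{B_r}(\mu+|Du|)^p\right)^{1/p},\qquad E(r;U)=\fint_{B_r}\left|DU-\fint_{B_r}DU\right|.
\]

\begin{lemma}\label{lem:approx}
Let $p\ge2$, $r\ge4d$ and $\delta=1/(p(p-1))$. If $u$ is a solution in $B_{3r}$, then \eqref{eq:eff} has a solution $\ol u$ in $B_r$ with
\[
\fint_{B_r}|DU-D\ol u|\le Cr^{-\delta}\Phi(3r).
\]
\end{lemma}

\begin{proof}
See Appendix \ref{app:lemmas}.
\end{proof}

We need two known estimates. First, let $p\ge2$, let $G\in C^1$ have $p$-structure, and suppose that $\dv G(D\ol u)=0$ in $B_r$. By \cite[Theorem 3.1]{DM},
\begin{equation}\label{eq:DM}
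E(\theta r;\ol u)\le C\theta^\gamma E(r;\ol u)\quad\text{for all }\theta\in(0,1),
\end{equation}
where $C$ and $\gamma>0$ depend only on $d$, $p$ and $K$. The $C^1$ assumption can be dropped. Indeed, mollify $G$ at scale $\sigma$ and subtract the value at $0$. The result has $p$-structure with $\mu+\sigma$ in place of $\mu$ and a constant independent of $\sigma$. By monotonicity, the solutions with boundary values $\ol u$ converge to $\ol u$ in $W^{1,p}$ as $\sigma\downarrow0$. For $2\le p\le4$, Theorem \ref{thm:pos} therefore makes \eqref{eq:DM} available for $G=\ol A$.

Second, the Caccioppoli inequality and local boundedness (\cite[Chapters 6 and 7]{Giu}) give $\Phi(r)\le C\mu+Cr^{-1}\fint_{B_{2r}}|u-s|$ for every constant $s$. Since $\fint_{B_{2r}}|u-U|\le C\Phi(3r)$ for $r\ge4d$, the Poincar\'e inequality yields
\begin{equation}\label{eq:cacc}
\Phi(r)\le C\mu+C\fint_{B_{2r}}|DU|+Cr^{-1}\Phi(3r).
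\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
Write $E(r)=E(r;U)$. By Lemma \ref{lem:approx} and \eqref{eq:DM}, we can fix $\theta\in(0,1)$ so that
\begin{equation}\label{eq:iter}
E(\theta r)\le\tfrac12E(r)+Cr^{-\delta}\Phi(3r)\quad\text{for }4d\le r\le R/3.
\end{equation}
Let $\rho\ge4d$ be a constant to be chosen. We may assume that $R\ge6\rho$, since the claim is trivial otherwise. Put $\Phi^*=\max_{\rho\le r\le R}\Phi(r)$ and $r_j=\theta^jR/3$. Let $n$ be the last index with $r_n\ge\rho$. Summing \eqref{eq:iter} gives
\[
\sum_{j\le n}E(r_j)\le C\Phi(R)+C\rho^{-\delta}\Phi^*.
\]
The means of $DU$ on $B_{r_j}$ and $B_{r_{j+1}}$ differ by at most $CE(r_j)$. Hence $\fint_{B_{r_j}}|DU|$ obeys the same bound for every $j\le n$.

For $\rho\le r\le R/6$, choose $j\le n$ with $r_{j+1}<2r\le r_j$. Then \eqref{eq:cacc} gives
\[
\Phi(r)\le C\Phi(R)+C\rho^{-\delta}\Phi^*.
\]
This also holds trivially for $R/6\le r\le R$. Choosing $\rho$ with $C\rho^{-\delta}\le\frac12$, we obtain $\Phi^*\le C\Phi(R)$. Finally, $\Phi(r)\le C\Phi(\rho)$ for $1\le r\le\rho$.
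\end{proof}

\appendix

\section{Proofs of Lemmas \ref{lem:orth} and \ref{lem:approx}}\label{app:lemmas}

We use the following special case of the in-approximation theorem of Gromov and M\"uller--\v Sver\'ak (\cite[Section 3]{MS}). Let $\mathcal U_1,\mathcal U_2,\ldots$ be uniformly bounded open sets of $2\times2$ matrices, and let $\mathcal K$ be compact. Suppose that every matrix in $\mathcal U_i$ lies on a segment of rank-one direction with endpoints in $\mathcal U_{i+1}$, and that $\sup_{\mathcal U_i}\dist(\,\cdot\,,\mathcal K)\to0$. Then, for every $X\in\mathcal U_1$ and every bounded Lipschitz domain, there is a Lipschitz map $f$ with boundary values $Xx$ and $Df\in\mathcal K$ almost everywhere.

\begin{proof}[Proof of Lemma \ref{lem:orth}]
Let $h(X)=X^1\cdot X^2$ be the product of the rows of $X$. If $h(X)=0$, take $f=Xx$. We treat $h(X)>0$; the other case follows by reversing the sign of $h$ throughout.

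The rows of $X$ are independent, so there is a unit vector $e$ with $(X^1\cdot e)(X^2\cdot e)<0$. Let $H=(Xe)\otimes e^\perp$. Then $\det(X+tH)=\det X$ for all $t$. For every matrix $X'$, the function $t\mapsto h(X'+tH)$ is a quadratic polynomial with the negative leading coefficient $(X^1\cdot e)(X^2\cdot e)$. If $X'$ lies in a small open ball $\mathcal O$ around $X$, this polynomial is positive exactly on a bounded interval containing $0$, whose endpoints depend continuously on $X'$.

Thus, for $\mathcal O$ small enough, the open set $\mathcal U_1=(\mathcal O+\R H)\cap\{h>0\}$ is bounded, and $\det\ge\frac12\det X$ on it. It is a union of open segments parallel to $H$ at whose endpoints $h$ vanishes. The sets $\mathcal U_i=\mathcal U_1\cap\{h<1/i\}$, $i\ge2$, and $\mathcal K=\ol{\mathcal U_1}\cap\{h=0\}$ satisfy the hypotheses above. Since $\mathcal K$ depends only on $X$, the lemma follows.
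\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
As in \cite{MSt}, we compare $u$ with its integer translates. Write $g^z=g(\,\cdot+z)$. Below, $z$ ranges over the points of $\Z^d$ with $|z|\le2d$.

\smallskip
\textbf{Step 1: $Du$ is nearly periodic.} The function $u^z$ solves the same equation as $u$. Test the difference of the two equations with $\varphi^2(u^z-u)$, where $\varphi$ is a cutoff between $B_{2r}$ and $B_{5r/2}$. With $w=\mu+|Du|+|Du^z|$, we get
\[
\int_{B_{2r}}w^{p-2}|Du^z-Du|^2\le\frac C{r^2}\int_{B_{5r/2}}w^{p-2}|u^z-u|^2\le\frac C{r^2}\int_{B_{3r}}(\mu+|Du|)^p.
\]
For $x\in B_r$, define
\[
h(x)=\|\mu+|Du|\|_{L^p(B_{5d}(x))},\qquad\omega(x)=\sum_z\|Du^z-Du\|_{L^p(B_{3d}(x))}.
\]
Since $|Du^z-Du|\le w$, it follows that
\begin{equation}\label{eq:ho}
\fint_{B_r}h^p\le C\Phi(3r)^p,\qquad\fint_{B_r}\omega^p\le Cr^{-2}\Phi(3r)^p.
\end{equation}

\smallskip
\textbf{Step 2: the averaged flux.} Let $J=\chi*A(\,\cdot\,,Du)$, which is divergence-free in $B_r$. We claim that
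\begin{equation}\label{eq:point}
|J(x)-\ol A(DU(x))|\le Ch(x)^{p-3/2}\omega(x)^{1/2}\quad\text{for }x\in B_r.
\end{equation}
Put $\chi_x=\chi(x-\cdot\,)$, and let $\vartheta=\partial_i\chi_x$. The integer translates of $\chi_x$ sum to $1$, and those of $\vartheta$ sum to $0$. Therefore, for every locally integrable $g$,
\begin{equation}\label{eq:cancel}
\left|\int\vartheta g\right|=\left|\sum_z\int\vartheta\,\chi_x^z\,(g-g^z)\right|\le C\sum_z\|g^z-g\|_{L^1(B_d(x))}.
\end{equation}
Applying this to $g=Du$, with $x$ replaced by nearby points, gives $|D^2U|\le C\omega$ on $B_{2d}(x)$. Here and below $h=h(x)$ and $\omega=\omega(x)$.

Let $\xi=DU(x)$, so that $\mu+|\xi|\le Ch$, and set
\[
f=u-u_\xi,\qquad Y=A(\,\cdot\,,Du)-A(\,\cdot\,,Du_\xi).
\]
By \eqref{eq:energy} and a suitable choice of the additive constant in $u_\xi$,
\[
\|f\|_{L^p(B_{3d}(x))}\le Ch,\qquad\|Y\|_{L^{p'}(B_{3d}(x))}\le Ch^{p-1}.
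\]
The function $f^z-f=u^z-u-\xi\cdot z$ has gradient $Du^z-Du$. Its mean with weight $\chi_x$ is $U(x+z)-U(x)-\xi\cdot z=O(\omega)$. Also, $Y^z-Y=A(\,\cdot\,,Du^z)-A(\,\cdot\,,Du)$. The Poincar\'e and H\"older inequalities give
\[
\|f^z-f\|_{L^p(B_d(x))}\le C\omega,\qquad\|Y^z-Y\|_{L^{p'}(B_d(x))}\le Ch^{p-2}\omega.
\]
Now test $\dv Y=0$ with $\chi_xf$ and apply \eqref{eq:cancel} to $fY$:
\[
\int\chi_xY\cdot Df=-\int fY\cdot D\chi_x\le Ch^{p-1}\omega.
\]
With $w=\mu+|Du|+|Du_\xi|$, the $p$-structure gives $|Y|^2\le Cw^{p-2}\,Y\cdot Df$. Since $\int\chi_xg=\av g$ for periodic $g$, we conclude that
\[
|J(x)-\ol A(\xi)|^2=\left|\int\chi_xY\right|^2\le C\int\chi_xw^{p-2}\int\chi_xY\cdot Df\le Ch^{2p-3}\omega.
\]
This proves \eqref{eq:point}.

\smallskip
\textbf{Step 3: comparison.} By \eqref{eq:ho}, \eqref{eq:point} and H\"older's inequality,
\[
\fint_{B_r}|J-\ol A(DU)|^{p'}\le Cr^{-1/(p-1)}\Phi(3r)^p.
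\]
Let $\ol u\in U+W^{1,p}_0(B_r)$ solve \eqref{eq:eff}. By $(\mathrm M_p)$, which follows from Theorem \ref{thm:pos}, and by $\dv J=0$,
\[
c\fint_{B_r}|DU-D\ol u|^p\le\fint_{B_r}(\ol A(DU)-J)\cdot(DU-D\ol u).
\]
Hence $\fint_{B_r}|DU-D\ol u|^p\le Cr^{-1/(p-1)}\Phi(3r)^p$, and the lemma follows.
\end{proof}

\end{document}
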